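\documentclass[12pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\begin{center}
\begin{Large}
\textbf{Unit and distinct distances in $\ell_p$-spaces\\ with a generic exponent}
\end{Large}

Claude. Autonomous unpublished manuscript
\end{center}

\tableofcontents

\begin{abstract}
We study the two distance problems of Erd\H{o}s in the $\ell_p$-norm. For all but countably many $p>1$, any $n$ points in the plane span $O(n\log^2n)$ unit distances, and one of the points determines at least $cn$ distinct distances. The first bound is sharp up to a factor $o(\log n)$, and the second up to a constant. For the same exponents, $n$ points in any fixed dimension determine $n^{1-o(1)}$ distinct distances.
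\end{abstract}

\section{Introduction}

Fix a real number $p>1$ and give $\R^d$ the norm $\|a\|_p=(|a_1|^p+\ldots+|a_d|^p)^{1/p}$. Throughout, $\log$ is the logarithm to base $2$. We shall study the following quantities.

\begin{definition}
The number $U_p(n)$ is the largest possible number of unordered pairs at distance $1$ among $n$ points of the plane. For a finite set $P\subset\R^d$ and a point $a\in P$, the number $\Delta_p(a,P)$ is the cardinality of the set $\{\|a-b\|_p: b\in P\}$.
\end{definition}

In 1946 Erd\H{o}s \cite{E} raised the problems of estimating the numbers of unit and of distinct distances in the Euclidean plane. He expected that $U_2(n)=n^{1+o(1)}$ and that $n$ points always determine $n^{1-o(1)}$ distances. In 1984 Spencer, Szemer\'edi and Trotter \cite{SST} proved that $U_2(n)=O(n^{4/3})$. Guth and Katz \cite{GK} confirmed the second conjecture. The first was disproved in 2026 by a construction announced by OpenAI, see \cite{Rem}.

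Both problems have long been studied for other norms \cite[Chapter 5]{BMP}. The bound $O(n^{4/3})$ holds for every strictly convex norm in the plane, and to my knowledge nothing better was known for any $\ell_p$-norm with $1<p<\infty$, $p\neq2$. For distinct distances in the $\ell_p$-plane, Garibaldi \cite{G} obtained a lower bound of order $n^{4/5}$ in 2004. For integer $p$ this was later raised to $n^{6/7-\varepsilon}$ \cite{PR}.

Much more is known for norms that are typical in the sense of Baire category. In 2011 Matou\v{s}ek \cite{M} bounded the number of unit distances for such planar norms by $O(n\log n\log\log n)$. Alon, Buci\'c and Sauermann \cite{ABS} improved this to $n\log n$, which is asymptotically sharp \cite{GST}. They also showed that a typical norm gives at least $(1-o(1))n$ distinct distances.

The results on typical norms rely on perturbing the unit sphere independently at arbitrarily many places, so they say nothing about a prescribed family of norms. This leads to the following question: \textit{do the conjectures of Erd\H{o}s hold in the $\ell_p$-plane when the single parameter $p$ is generic?} We show that both of them do.

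\paragraph{Main results.}
The genericity condition is stated in Definition \ref{def:generic}. It depends neither on the number of points nor on the dimension, and it excludes only countably many exponents.

\begin{theorem}\label{th:unit}
For every generic $p>1$ and every $n$,
$$U_p(n)\le 8n\log^2(2n).$$
\end{theorem}

\begin{theorem}\label{th:distinct}
There are positive constants $c_d$, depending only on $d$, with the following property. For every generic $p>1$, every set $P\subset\R^d$ of $n$ points contains a point $a$ such that
\begin{enumerate}
\item $\Delta_p(a,P)\ge c_2\,n$ if $d=2$;
\item $\Delta_p(a,P)\ge c_d\,n/(\log 2n)^{2d(d+1)}$ if $d\ge3$.
\end{enumerate}
\end{theorem}

Equally spaced points on a line show that the order $n$ cannot be improved. For comparison, a cubic grid of $n$ points in Euclidean $\R^d$ determines only $O(n^{2/d})$ distances.

Theorem \ref{th:unit} cannot be strengthened to the bound $O(n\log n)$ that holds for typical norms.

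\begin{theorem}\label{th:lower}
For every generic $p>1$ there is $c>0$ such that for all large $n$
$$U_p(n)\ge c\,n\log n\,\frac{\log\log n}{\log\log\log n}.$$
\end{theorem}

For a fixed number of points the set of exceptional exponents is finite.

\begin{corollary}
For given $n$ and $d$, the conclusions of Theorems \ref{th:unit} and \ref{th:distinct} hold for all but finitely many $p>1$.
\end{corollary}
\begin{proof}
The set of $p$ for which a conclusion fails is definable in the real exponential field. By Wilkie's theorem \cite{W}, such a set is a finite union of points and intervals. It is also countable, and hence finite.
\end{proof}

One part of the proof resembles Dukov's work \cite{D} on multiple limit cycles born from hyperbolic polycycles. There, passing to logarithmic derivatives turns an excessive coincidence between power functions into a homogeneous system whose coefficients are integer polynomials in the exponents. The resultant of the system is then shown to be nontrivial by looking near a degenerate value of the exponents. Our steps are similar, but we differentiate with respect to the exponent itself. Our system is linear, and the degenerate exponent is $0$ rather than $1$.

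To reach the linear system we use the method of Ax \cite{Ax}. The outcome, Proposition \ref{prop:indep}, is a differential variant of the Schanuel property of generic powers proved by Bays, Kirby and Wilkie \cite{BKW}, who also combine Ax's work with linear algebra in the exponent. The further step is to turn it into a pair of valuations that separate coordinate differences (Proposition \ref{prop:val}), and to count distances with these valuations.

Section \ref{sec:poly} constructs the valuations and proves Theorem \ref{th:unit}, apart from one lemma which is proved in Section \ref{sec:res}. Theorems \ref{th:distinct} and \ref{th:lower} are proved in Sections \ref{sec:distinct} and \ref{sec:lower}.

\section{From power functions to polynomials}\label{sec:poly}

\subsection{Differentiation with respect to the exponent}

A \textit{derivation} of $\R$ is an additive map $D:\R\to\R$ that satisfies the Leibniz rule. It need not be continuous.

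\begin{definition}\label{def:generic}
A real number $p$ is \textit{generic} if for every finite list $\ell_1,\ldots,\ell_r\in\R$ there is a derivation $D$ of $\R$ such that
$$Dp=1,\qquad D(e^{\ell_i})=e^{\ell_i}D\ell_i,\quad i=1,\ldots,r.$$
\end{definition}

This is the property of exponentially transcendental numbers used in \cite{BKW}. The next lemma is known, but we include its short proof.

\begin{lemma}\label{lmm:countable}
All but countably many real numbers are generic.
\end{lemma}
\begin{proof}
For each $r$ and each ideal $I\subset\Q[t,X_1,\ldots,X_r,Y_1,\ldots,Y_r]$, consider the real analytic set
$$Z_I=\{(t,\ell)\in\R^{1+r}: f(t,\ell_1,\ldots,\ell_r,e^{\ell_1},\ldots,e^{\ell_r})=0\text{ for all }f\in I\}.$$
There are countably many such sets. Each of them is a countable union of connected analytic submanifolds. Subdividing along the critical set of $t$ and inducting on the dimension, we may assume that on each piece the function $t$ is either constant or has no critical points. The values of $t$ on the pieces of the first kind form a countable set.

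Let $p$ lie outside this set, and let $\ell\in\R^r$. Take for $I$ the ideal of all polynomial relations between $p$, the $\ell_i$ and the $e^{\ell_i}$. A piece of $Z_I$ through $(p,\ell)$ has a tangent vector $(1,\xi)$ at this point. Hence the vector with components $1$, $\xi_i$, $e^{\ell_i}\xi_i$ annihilates the differential of every $f\in I$. Therefore the rules
$$Dp=1,\qquad D\ell_i=\xi_i,\qquad D(e^{\ell_i})=e^{\ell_i}\xi_i$$
define a derivation from the field generated by these numbers into $\R$. Since the characteristic is zero, it extends to $\R$.
\end{proof}

The kernel $C$ of a derivation is a subfield of $\R$ containing every real number algebraic over it. If $Dp=1$, then $p$ is transcendental over $C$, and in particular over $\Q$.

\subsection{Equations for logarithmic differentials}\label{sec:equations}

From now on $p>1$ is generic. For a subfield $C\subset\R$, let $\Omega_{\R/C}$ be the real vector space of K\"ahler differentials. We use the following result \cite[Proposition 4]{R}.

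\medskip\noindent\textbf{Rosenlicht's lemma.} \textit{Let $\gamma_1,\ldots,\gamma_m\in C$ be linearly independent over $\Q$, let $u_1,\ldots,u_m\in\R\setminus\{0\}$, and let $f\in\R$. If $\sum\gamma_k\,du_k/u_k=df$ in $\Omega_{\R/C}$, then every $u_k$ is algebraic over $C$.}
\medskip

\begin{proposition}\label{prop:indep}
Let $g_1,\ldots,g_r$ be multiplicatively independent positive numbers, and put $h_i=g_i^p$. If $z\in\R^r$ satisfies
\begin{align}
\sum_{i=1}^r z_i\frac{dg_i}{g_i}=0,\qquad \sum_{i=1}^r z_i\frac{dh_i}{h_i}=0\label{eq:rel}
\end{align}
in $\Omega_{\R/\Q}$, then $z=0$.
\end{proposition}

\begin{proof}
Put $\ell_i=\ln g_i$. Definition \ref{def:generic}, applied to the numbers $\ell_i$ and $p\ell_i$, gives a derivation with
\begin{align}
Dp=1,\qquad \frac{Dg_i}{g_i}=D\ell_i,\qquad \frac{Dh_i}{h_i}=D(p\ell_i)=\ell_i+pD\ell_i.\label{eq:D}
\end{align}
Let $C=\ker D$. We work in $\Omega_{\R/C}$, where (\ref{eq:rel}) still holds. Consider the forms
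$$\varphi_i=d(p\ell_i)-\frac{dh_i}{h_i},\qquad \psi_i=d\ell_i-\frac{dg_i}{g_i}.$$
Writing a dot for the sum over $i$, put
\begin{align*}
N&=\{(\alpha,\beta)\in\R^r\times\R^r:\ \alpha\cdot\varphi+\beta\cdot\psi=0\},\\
\Lambda&=\{(\alpha,\beta)\in\Q^r\times\Q^r:\ (p\alpha+\beta)\cdot\ell\in C\}.
\end{align*}
We first show that $N$ lies in the real span of the rational vector space $\Lambda$.

The Lie derivative $\mathfrak D(f\,du)=(Df)\,du+f\,d(Du)$ is a well-defined additive operator on $\Omega_{\R/C}$, and $\mathfrak D(du/u)=d(Du/u)$. By (\ref{eq:D}), $\mathfrak D\varphi_i=\mathfrak D\psi_i=0$. Hence $N$ is preserved when $D$ is applied to all coordinates. Take the basis of $N$ in reduced row echelon form. The derivative of a basis vector belongs to $N$ and vanishes in every pivot position, so it is zero. Thus $N$ is spanned by vectors with entries in $C$.

Write such a vector as $(\alpha,\beta)=\sum_k\gamma_k(\alpha^k,\beta^k)$, where the $\gamma_k\in C$ are linearly independent over $\Q$ and $\alpha^k,\beta^k\in\Z^r$. Put $u_k=\prod_i h_i^{\alpha^k_i}g_i^{\beta^k_i}$. The equation defining $N$ becomes
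$$\sum_k\gamma_k\frac{du_k}{u_k}=d\big((p\alpha+\beta)\cdot\ell\big).$$
By Rosenlicht's lemma, $u_k\in C$. Then (\ref{eq:D}) gives
$$D\big((p\alpha^k+\beta^k)\cdot\ell\big)=\frac{Du_k}{u_k}=0,$$
so $(\alpha^k,\beta^k)\in\Lambda$, as required.

Now apply the linear functional $du\mapsto Du$ to both equations (\ref{eq:rel}). By (\ref{eq:D}) we get $z\cdot D\ell=0$ and then $z\cdot\ell=0$. Using (\ref{eq:rel}) once more,
$$z\cdot\varphi-p\,z\cdot\psi=(z\cdot\ell)\,dp=0.$$
Hence $(z,-pz)\in N$. The real span of $\Lambda$ is given by equations $A\alpha+B\beta=0$ with integer matrices $A$ and $B$. So $z$ solves the homogeneous system
\begin{align}
(A-tB)z=0\label{eq:system}
\end{align}
for $t=p$. For real $t$, this system has a nonzero solution exactly when its \textit{resultant}
$$\mathcal R(t)=\det\big((A-tB)^{\top}(A-tB)\big)\in\Z[t]$$
vanishes. We postpone the following lemma to Section \ref{sec:res}.

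\begin{lemma}\label{lmm:res}
The polynomial $\mathcal R$ is not identically zero.
\end{lemma}

Since $p$ is transcendental, $\mathcal R(p)\ne0$, and therefore $z=0$.
\end{proof}

\subsection{Passage to valuations}

A \textit{valuation} of a field is a homomorphism $v$ from its multiplicative group to an ordered abelian group such that $v(x+y)\ge\min(v(x),v(y))$, where $v(0)=\infty$. We have $v(-x)=v(x)$. If exactly one term of a sum has the smallest valuation, then the sum has that valuation. By Chevalley's theorem, a valuation extends to any larger field, possibly with a larger group of values.

The link between algebraic independence and valuations used below is standard in tropical geometry, see \cite{BG}.

\begin{proposition}\label{prop:val}
For every finitely generated multiplicative group $\Gamma\subset\R_{>0}$ there are valuations $v$ and $w$ of $\R$ such that the homomorphism
$$g\mapsto\big(v(g),\,w(g^p)\big)$$
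is injective on $\Gamma$.
\end{proposition}

\begin{proof}
Let $g_1,\ldots,g_r$ be a basis of $\Gamma$, and put $h_i=g_i^p$. Choose transcendence bases $s=(s_j)$ of $F_g=\Q(g_1,\ldots,g_r)$ and $t=(t_k)$ of $F_h=\Q(h_1,\ldots,h_r)$. Consider the matrix $J$ whose $i$-th row consists of the numbers
$$\frac1{g_i}\frac{\partial g_i}{\partial s_j}\in F_g\qquad\text{and}\qquad-\frac1{h_i}\frac{\partial h_i}{\partial t_k}\in F_h.$$
A linear relation between its rows gives a solution of (\ref{eq:rel}). By Proposition \ref{prop:indep}, $J$ has rank $r$.

Let $\mathcal A=F_g\otimes_\Q F_h$. Choose a minimal prime ideal $\mathfrak p$ contained in the kernel of the multiplication map $\mathcal A\to\R$, and let $F$ be the fraction field of $\mathcal A/\mathfrak p$. Both $F_g$ and $F_h$ embed in $F$. The ring $\mathcal A$ is a free module over the domain $\Q(s)\otimes_\Q\Q(t)$, and a minimal prime consists of zero divisors. So $\mathfrak p$ meets this domain only in zero. Hence $s$ and $t$ together form a transcendence basis of $F$.

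Let $\zeta_i\in F$ be the image of $g_i\otimes h_i^{-1}$. Regard $J$ as a matrix over $\mathcal A$. Its image over $F$ is the matrix of logarithmic derivatives of the $\zeta_i$ with respect to $(s,t)$. Some $r\times r$ minor has a nonzero image in $\R$, so it does not belong to $\mathfrak p$. By the Jacobian criterion, $\zeta_1,\ldots,\zeta_r$ are algebraically independent over $\Q$.

The lexicographic valuation of $\Q(\zeta_1,\ldots,\zeta_r)$ takes distinct values on distinct Laurent monomials. Extend it to a valuation $\nu$ of $F$. Restrict $\nu$ to $F_g$ and to $F_h$, and extend these restrictions to valuations $v$ and $w$ of $\R$. If $g=\prod g_i^{m_i}$ satisfies $v(g)=0$ and $w(g^p)=0$, then $\nu(\prod\zeta_i^{m_i})=0$. Hence all $m_i$ are zero.
\end{proof}

Given a finite set $P\subset\R^d$, we always take for $\Gamma$ the group generated by the nonzero numbers $|a_k-b_k|$, where $a,b\in P$ and $1\le k\le d$. We fix $v$ and $w$ as in Proposition \ref{prop:val}.

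\subsection{Valuations of differences}

The next lemma is a form of the heavy path decomposition of a tree \cite{ST}.

\begin{lemma}\label{lmm:lists}
Let $\nu$ be a valuation of $\R$ and let $u_1,\ldots,u_m\in\R$. The nonzero differences $u_i-u_j$ have at most $m-1$ distinct valuations. Moreover, there are lists $L_1,\ldots,L_m$, each of at most $\log m$ values, such that
$$\nu(u_i-u_j)\in L_i\cup L_j\quad\text{whenever }u_i\ne u_j.$$
\end{lemma}
\begin{proof}
We use induction on $m$. If all the $u_i$ coincide, take empty lists. Otherwise let $\alpha$ be the smallest valuation of a difference. The relation $\nu(u_i-u_j)>\alpha$ is an equivalence relation with at least two classes, and differences between distinct classes have valuation $\alpha$.

Apply the induction hypothesis inside each class. This gives the first assertion. For the second, choose one largest class and add $\alpha$ to the list of every index outside it. The other classes have at most $m/2$ elements, so no list becomes longer than $\log m$.
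\end{proof}

\subsection{Proof of Theorem \ref{th:unit}}

\begin{proof}
Let $P\subset\R^2$ have $n$ points. At most $2n$ pairs at unit distance are parallel to a coordinate axis. To each other pair $\{a,b\}$ at unit distance assign the vector $(x,y)=(|a_1-b_1|,|a_2-b_2|)$, and let $S$ be the set of these vectors. For $(x,y)\in S$ we have $x,y\in\Gamma$ and
\begin{align}
x^p+y^p=1.\label{eq:circle}
\end{align}
In particular, either coordinate determines the vector.

We claim that $S=S'\cup S''$, where each value of $v(x)$ occurs at most $2+\log n$ times on $S'$, and each value of $v(y)$ occurs at most $2+\log n$ times on $S''$.

By (\ref{eq:circle}), the set $S$ is covered by the three subsets
$$S_1=\{w(x^p)=0\},\qquad S_2=\{w(y^p)=0\},\qquad S_3=\{w(x^p)=w(y^p)\}.$$
By Proposition \ref{prop:val}, a vector of $S_1$ is determined by $v(x)$, and a vector of $S_2$ is determined by $v(y)$. Put $S_1$ into $S'$ and $S_2$ into $S''$.

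It remains to distribute $S_3$. The valuation $v$ is injective on the group $\Gamma_0=\{g\in\Gamma: w(g^p)=0\}$, and $y/x\in\Gamma_0$ for $(x,y)\in S_3$. Form a bipartite graph $H$ in which each $(x,y)\in S_3$ gives an edge from the left vertex $\alpha=v(x)$ to the right vertex $\beta=v(y)$. By Lemma \ref{lmm:lists}, $H$ has fewer than $2n$ vertices.

Along an edge we have $\beta-\alpha\in v(\Gamma_0)$. Choose a base vertex $\gamma_0$ in each connected component. For every vertex $\gamma$ of that component there is then a unique $\sigma_\gamma\in\Gamma_0$ with $v(\sigma_\gamma)=\gamma-\gamma_0$. Since $v$ is injective on $\Gamma_0$, every edge satisfies $y/x=\sigma_\beta/\sigma_\alpha$. Together with (\ref{eq:circle}) this gives
$$x^p=\frac{\sigma_\alpha^p}{\sigma_\alpha^p+\sigma_\beta^p},\qquad\text{so}\qquad w(x^p)=w(y^p)=-w(\sigma_\alpha^p+\sigma_\beta^p).$$
Attach the number $\sigma_\alpha^p$ to each left vertex and $-\sigma_\beta^p$ to each right vertex, and apply Lemma \ref{lmm:lists} with the valuation $w$. We obtain lists of length at most $\log 2n$ such that $-w(x^p)\in L_\alpha\cup L_\beta$ on every edge.

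Put $(x,y)$ into $S'$ if $-w(x^p)\in L_\alpha$, and into $S''$ otherwise. In the first case $v(x)$ leaves at most $\log 2n$ possibilities for $w(x^p)$, and hence for $x$ by Proposition \ref{prop:val}. In the second case the same holds for $y$. This proves the claim.

Now apply Lemma \ref{lmm:lists} to $v$ and the first coordinates of the points of $P$. A pair whose vector lies in $S'$ has an endpoint whose list contains $v(x)$. There are $n$ choices for this endpoint, at most $\log n$ for $v(x)$, at most $2+\log n$ for the vector, and $4$ for the signs. The same count with second coordinates applies to $S''$. In total there are at most
$$2n+8n\log n\,(2+\log n)\le 8n\log^2(2n)$$
unit distances. Theorem \ref{th:unit} is thus reduced to Lemma \ref{lmm:res}.
\end{proof}

\section{The resultant is not identically zero}\label{sec:res}

We keep the notation of Subsection \ref{sec:equations}.

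\begin{proof}[Proof of Lemma \ref{lmm:res}]
The polynomial $\mathcal R$ is the sum of the squares of the $r\times r$ minors of $A-tB$. If it is identically zero, then the system (\ref{eq:system}) has a nonzero solution over $\Q(t)$. After clearing denominators and dividing by a power of $t$, we obtain a polynomial solution that does not vanish at the degenerate exponent $t=0$:
$$z(t)=z^0+z^1t+\ldots+z^mt^m,\qquad z^j\in\Z^r,\quad z^0\neq0.$$
Put $z^{-1}=z^{m+1}=0$. Comparing coefficients gives $Az^j-Bz^{j-1}=0$. So $(z^j,-z^{j-1})$ is a rational vector in the real span of $\Lambda$, and hence lies in $\Lambda$. This means that
$$\gamma_j=(pz^j-z^{j-1})\cdot\ell\in C,\qquad j=0,\ldots,m+1.$$
The following sum telescopes:
$$\sum_{j=0}^{m+1}\gamma_jp^j=\sum_{j=0}^{m+1}\big(p^{j+1}z^j-p^jz^{j-1}\big)\cdot\ell=0.$$
Since $p$ is transcendental over $C$, all $\gamma_j$ vanish. In particular $\gamma_0=p\,z^0\cdot\ell=0$. This contradicts the multiplicative independence of $g_1,\ldots,g_r$.
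\end{proof}

The proofs of Propositions \ref{prop:indep} and \ref{prop:val} and of Theorem \ref{th:unit} are now complete.

\section{Proof of Theorem \ref{th:distinct}}\label{sec:distinct}

We find a dense set of pairs on which the $p$-th power of the distance is a sum of terms with different valuations. These terms can then be read off one at a time.

\subsection{Valuations of matrices of bounded rank}

\begin{lemma}\label{lmm:split}
For every $\varepsilon>0$ and $r\ge1$ there is $\varepsilon'>0$ with the following property. Let $Q$ be a finite set, and let $T$ be a real $Q\times Q$ matrix of rank at most $r$. Suppose that $T$ has no zeros on a set $E\subset Q^2$ with $|E|\ge\varepsilon|Q|^2$. Then for every valuation $\nu$ there are $a_0,b_0\in Q$ and $E'\subset E$ with $|E'|\ge\varepsilon'|Q|^2$ such that
\begin{align}
\nu T(a,b)=\nu T(a,b_0)+\nu T(a_0,b)-\nu T(a_0,b_0)\quad\text{for }(a,b)\in E',\label{eq:split}
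\end{align}
all four terms being finite.
\end{lemma}

\begin{proof}
Suppose that $a_1,\ldots,a_m,b_1,\ldots,b_m\in Q$ and that all pairs $(a_i,b_j)$ lie in $E$. Colour each choice of indices $i<i'$, $j<j'$ by the sign (positive, negative or zero) of
\begin{align}
\nu T(a_i,b_j)+\nu T(a_{i'},b_{j'})-\nu T(a_i,b_{j'})-\nu T(a_{i'},b_j).\label{eq:monge}
\end{align}
By the product Ramsey theorem \cite[Section 5.1]{GRS}, for a suitable $m=m(r)$ there are $r+1$ row indices and $r+1$ column indices on which the colour is constant.

Consider the expansion of the corresponding determinant. If the sign is negative, then exchanging an inverted pair in a permutation strictly lowers the valuation of its term. So the diagonal term is the only one of smallest valuation, and the determinant is nonzero. If the sign is positive, the same holds for the antidiagonal term. Both cases contradict the bound on the rank. Hence (\ref{eq:monge}) vanishes for some indices.

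Choose the $a_i$ and $b_j$ independently and uniformly in $Q$. By two applications of Jensen's inequality, all $m^2$ pairs lie in $E$ with probability at least $\varepsilon^{m^2}$. There are fewer than $m^4$ choices of indices. So with probability at least $\varepsilon'=\varepsilon^{m^2}/m^4$, a random quadruple $(a,a_0,b,b_0)$ has its four pairs in $E$ and satisfies (\ref{eq:split}). It remains to fix the best $a_0$ and $b_0$.
\end{proof}

\subsection{Separation of the coordinates}

\begin{proposition}\label{prop:structure}
There is $\delta=\delta(d)>0$ such that for every nonempty $P_0\subset P$ one can find
\begin{itemize}
\item a subset $Q\subset P_0$ and distinct coordinate functions $t_1,\ldots,t_s$, $0\le s\le d$, whose values together determine a point of $Q$;
\item functions $K_j$ with $\|a-b\|_p^p=\sum_{j=1}^sK_j(t_j(a),t_j(b))$ for $a,b\in Q$;
\item a set $E\subset Q^2$ with $|E|\ge\delta|P_0|^2$.
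\end{itemize}
These have the following properties, where $E_j=\{(t_j(a),t_j(b)):(a,b)\in E\}$.
\begin{enumerate}
\item On $E$ we have $wK_1<\ldots<wK_s<\infty$.
\item For each $j$ and all $y\ne y'$, at most two numbers $x$ satisfy $(x,y),(x,y')\in E_j$ and $wK_j(x,y)=wK_j(x,y')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call $(Q;t_1,\ldots,t_s)$ \textit{admissible} if every coordinate is, on $Q$, either constant or a nondegenerate fractional linear function of one of the $t_j$. We attach each coordinate of the second kind to one such $t_j$, and $t_j$ to itself. The set $P_0$ with all $d$ coordinates is admissible.

We shall find $\varepsilon,\kappa>0$, depending only on $d$, such that for every admissible collection one of two things happens. Either there is a set $E$ with $|E|\ge\varepsilon|Q|^2$ and properties 1 and 2, or some subset of at least $\kappa|Q|$ points is admissible with $s-1$ coordinates. This proves the proposition with $\delta=\varepsilon\kappa^{2d}$. If $s=0$, then $Q$ is one point and we take $E=Q^2$. So assume that $s\ge1$.

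A nondegenerate fractional linear function $f$ satisfies
$$|f(x)-f(y)|=|x-y|\,|f'(x)|^{1/2}\,|f'(y)|^{1/2}.$$
Collecting the coordinates attached to $t_j$, we obtain the required formula for the distance with
$$K_j(x,y)=|x-y|^p\,G_j(x,y),$$
where $G_j$ is positive and has rank at most $d$.

We require $\kappa\le1/(2d)$. If some $t_j$ is constant on at least $\kappa|Q|$ points, pass to these points and discard $t_j$. Otherwise at least half of the pairs $(a,b)\in Q^2$ satisfy $t_j(a)\neq t_j(b)$ for all $j$. Among them, keep the pairs giving the most frequent ordering, with ties allowed, of $wK_1,\ldots,wK_s$. Then, for each $j$, apply Lemma \ref{lmm:split} to $v$ and $t_j(a)-t_j(b)$, and again to $w$ and $G_j(t_j(a),t_j(b))$.

We obtain a set $E$ with $|E|\ge\varepsilon|Q|^2$, where $\varepsilon=\varepsilon(d)$ does not depend on $\kappa$. On $E_j$, each of $v(x-y)$ and $wG_j(x,y)$ is a function of $x$ plus a function of $y$. Now fix $\kappa=\min\big(\varepsilon^4/4,\,1/(2d)\big)$.

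Suppose that the four pairs $(x,y)$, $(x,y')$, $(x',y)$, $(x',y')$ lie in $E_j$. Then the cross-ratio
$$\chi=\frac{(x-y)(x'-y')}{(x-y')(x'-y)}$$
satisfies $|\chi|\in\Gamma$ and
\begin{align}
v(\chi)=0,\quad w(|\chi|^p)=wK_j(x,y)+wK_j(x',y')-wK_j(x,y')-wK_j(x',y).\label{eq:cross}
\end{align}
If both $x$ and $x'$ satisfy the conditions in property 2, then (\ref{eq:cross}) and Proposition \ref{prop:val} give $\chi=\pm1$. For fixed $x'$ and $y\ne y'$, the cross-ratio is a nondegenerate fractional linear function of $x$. So there are at most two values of $x$, and property 2 holds.

If the chosen ordering has no ties, property 1 holds after renumbering. Otherwise $wK_i=wK_j$ on $E$ for some $i\ne j$. Consider the quadruples $(a,a',b,b')\in Q^4$ with $\{a,a'\}\times\{b,b'\}\subset E$. Let $\chi_i$ and $\chi_j$ be the cross-ratios of their coordinates $t_i$ and $t_j$. By (\ref{eq:cross}) and Proposition \ref{prop:val}, $\chi_i=\pm\chi_j$.

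There are at least $\varepsilon^4|Q|^4$ such quadruples. At most $2\kappa|Q|^4$ of them have $t_i(b)=t_i(b')$ or $t_j(b)=t_j(b')$, and we discard these. We can then fix $a',b,b'$ and a sign so that $\chi_i=\pm\chi_j$ holds for at least $\varepsilon^4|Q|/4\ge\kappa|Q|$ points $a$. On these points $t_j$ is a nondegenerate fractional linear function of $t_i$. Pass to them and discard $t_j$.
\end{proof}

\subsection{Counting the distances}

\begin{proof}[Proof of Theorem \ref{th:distinct}]
\textbf{Case $d=2$.} Apply Proposition \ref{prop:structure} with $P_0=P$. As is usual in this problem, we count isosceles triples: these are the $(a,b,b')$ with $(a,b),(a,b')\in E$ and $\|a-b\|_p=\|a-b'\|_p$. Call a triple \textit{trivial} if $|a_k-b_k|=|a_k-b'_k|$ for $k=1,2$. There are at most $4n^2$ trivial triples.

Fix $b\ne b'$, and let $j$ be the first index with $t_j(b)\ne t_j(b')$. In the equation $\|a-b\|_p^p=\|a-b'\|_p^p$ the terms $K_1,\ldots,K_{j-1}$ cancel. Taking the valuation $w$ and using property 1, we get
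$$wK_j(t_j(a),t_j(b))=wK_j(t_j(a),t_j(b')).$$
By property 2 there are at most two possibilities for $t_j(a)$.

If $s=1$, then $t_j(a)$ determines $a$. If $s=2$, let $u,y,y'$ be the remaining coordinates of $a,b,b'$. Once $t_j(a)$ is fixed, the value of $|u-y|^p-|u-y'|^p$ is fixed too. If $y=y'$, the triple is trivial. If $y\ne y'$, this function of $u$ is strictly monotone because $p>1$, so $u$ is determined.

Thus there are at most $6n^2$ isosceles triples. Grouping the pairs of $E$ by $a$ and by the distance, we obtain from the Cauchy--Schwarz inequality
$$\delta^2n^4\le|E|^2\le6n^2\sum_{a\in P}\Delta_p(a,P).$$
This proves the first assertion with $c_2=\delta^2/6$.

\paragraph{Case $d\ge3$.} Put $\lambda=\log2n$. For each $a\in P$ and each $k$, count the points of $P$ with the same $k$-th coordinate as $a$, and round this number down to a power of $2$. There is a set $P_0$ of at least $n/\lambda^d$ points for which the results $N_1,\ldots,N_d$ are the same. On $P_0$ the $k$-th coordinate takes at most $n/N_k$ values, each at most $2N_k$ times. Apply Proposition \ref{prop:structure} to $P_0$, so that $|E|\ge\delta n^2/\lambda^{2d}$.

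For $(x,y)\in E_j$, let $\mu_j(x,y)$ be the number of $y'\neq y$ with $(x,y')\in E_j$ and $wK_j(x,y')=wK_j(x,y)$. If $t_j$ is the $k$-th coordinate, property 2 gives
$$\sum_{(x,y)\in E_j}\mu_j(x,y)\le2(n/N_k)^2.$$
Each element of $E_j$ comes from at most $4N_k^2$ pairs of $E$. So the sum of $\mu_j(t_j(a),t_j(b))$ over $E$ is at most $8n^2$. Consequently at least half of the pairs in $E$ satisfy
$$\mu_j(t_j(a),t_j(b))\le\mu:=16d\lambda^{2d}/\delta\qquad\text{for all }j.$$
Call these pairs \textit{good}.

Suppose that we know $a$ and $\|a-b\|_p$ for a good pair $(a,b)$. By property 1 we know $wK_1$, which leaves at most $\mu+1$ possibilities for $t_1(b)$. Each of them determines $K_1$. Subtracting $K_1$ from $\|a-b\|_p^p$, we find $wK_2$, and we continue in the same way. Altogether there are at most $(\mu+1)^d$ possibilities for $b$. Hence
$$\sum_{a\in P}\Delta_p(a,P)\ge\frac{|E|}{2(\mu+1)^d}\ge\frac{c_d\,n^2}{\lambda^{2d(d+1)}},$$
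which proves the second assertion.
\end{proof}

\section{Sets with many unit distances}\label{sec:lower}

The second logarithm in Theorem \ref{th:unit} came from the set $S_3$. We now construct such a set from the two middle layers of a hypercube.

\begin{proof}[Proof of Theorem \ref{th:lower}]
Let $L=2h+1$ with $h\ge1$. Put $m_i=M+i$ and $\rho_i=m_i^{-p}$ for $i=1,\ldots,L$, where $M$ is the least positive integer for which $h\rho_1<(h+1)\rho_L$. Then $M=O(L^2)$. Here and below the implied constants may depend on $p$.

The numbers $\rho_i$ are linearly independent over $\Q$. To see this, apply Definition \ref{def:generic} to the numbers $\ln m_i$ and $-p\ln m_i$. The resulting derivation satisfies $D\ln m_i=0$ and $D\rho_i=-\rho_i\ln m_i$. Differentiating a rational relation $\sum q_i\rho_i=0$ repeatedly gives $\sum q_i\rho_i(\ln m_i)^j=0$ for all $j\ge0$. By the Vandermonde determinant, all $q_i$ vanish. In particular, the sums $\rho(I)=\sum_{i\in I}\rho_i$ are distinct for distinct $I\subset\{1,\ldots,L\}$.

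Choose $\theta$ strictly between $h\rho_1$ and $(h+1)\rho_L$. For subsets $I$ of size $h$ and $J$ of size $h+1$, define the positive numbers
$$\sigma_I=(\theta-\rho(I))^{1/p},\qquad\tau_J=(\rho(J)-\theta)^{1/p}.$$
There are $k=2\binom Lh$ such subsets in all. If $J=I\cup\{i\}$, then $\sigma_I^p+\tau_J^p=\rho_i$, so
\begin{align}
(m_i\sigma_I,\ m_i\tau_J)\label{eq:vectors}
\end{align}
is a unit vector. The $p$-th power of its first coordinate is $(\theta-\rho(I))/\rho_i$, and different pairs $(I,i)$ give different affine functions of $\theta$. By avoiding finitely many values of $\theta$, we make all the vectors (\ref{eq:vectors}) distinct. They lie in the open positive quadrant, and their number is $k(h+1)/2\ge kL/4$.

Put $R=4m_L$, and let $X$ be the set of points
$$\Big(\sum_Ix_I\sigma_I,\ \sum_Jy_J\tau_J\Big),\qquad x_I,y_J\in\{0,1,\ldots,R-1\}.$$
Then $|X|\le R^k$. Every maximal progression in $X$ with step $(\sigma_I,0)$ has at least $R$ terms. So $a-(m_i\sigma_I,0)\in X$ for at least three quarters of the points $a\in X$. The same is true of $a+(0,m_i\tau_J)$. Hence each vector (\ref{eq:vectors}) is the difference of at least $|X|/2$ pairs, and $X$ spans at least $kL|X|/8$ unit distances.

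If $R^k\le n$, we take $\lfloor n/|X|\rfloor$ disjoint translates of $X$ and obtain
$$U_p(n)\ge nkL/16.$$
Choose the largest $h$ with $R^k\le n$. When $h$ increases by one, $k$ grows by a factor of at most $4$, and $\log R\asymp\log L$. Therefore $k\log L\asymp\log n$. Also $L\asymp\log k\asymp\log\log n$. Substituting these estimates gives the theorem.
\end{proof}

\section{Open questions}

For generic $p$, Theorem \ref{th:distinct} determines the order of the least number of distinct distances in the plane. For unit distances a gap of slightly less than $\log n$ remains, and it comes entirely from the set $S_3$.

\begin{conjecture}
For generic $p>1$, the lower bound of Theorem \ref{th:lower} gives the true order of $U_p(n)$.
\end{conjecture}

Our argument needs a derivation that moves the exponent. It therefore gives no asymptotic information for any algebraic $p$. The Euclidean case shows that some exponents must be excluded from Theorem \ref{th:unit}, but they may be much fewer than Definition \ref{def:generic} allows.

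\begin{conjecture}
For every irrational $p>1$ one has $U_p(n)=n^{1+o(1)}$.
\end{conjecture}

In dimension $d\ge4$, two $\ell_p$-circles in complementary coordinate planes give a quadratic number of unit distances for every $p$. I do not know whether an almost linear bound holds for generic $p$ in dimension $3$. Nor do I know whether the logarithmic factor in the second part of Theorem \ref{th:distinct} can be removed.

\end{document}
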